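\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{problem}[definition]{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\res}[2]{\langle #1,#2\rangle}

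\title{Colored link homology and the algebra of BPS states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The triply graded homology of a link can be colored by arbitrary exterior powers. We construct a supercommutative product on the direct sum over all colors, for every link and every sufficiently large framing matrix. We prove that this algebra is free, and that its generators in each color form a free module of finite rank over a polynomial ring in one variable. This yields finite-dimensional spaces of BPS states for all links. It proves the refined Ooguri--Vafa conjecture for exterior colors: integrality holds in every framing, and positivity in all large framings. For each $n$, the free algebra carries a differential whose cohomology is the colored $\mathfrak{sl}_n$ homology in all colors at once.
\end{abstract}

\maketitle
\tableofcontents

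\section{Introduction}

M. Khovanov and L. Rozansky used matrix factorizations to lift the quantum $\mathfrak{sl}_n$ link invariant to a homology theory \cite{KR1}. Y. Yonezawa \cite{Yo} and H. Wu \cite{Wu} extended their construction to links whose components are colored by exterior powers of the vector representation. When the potential is set to zero, the factorizations become Koszul complexes of bimodules. The result is a triply graded theory which does not depend on $n$ \cite{KR2,Kh,MSV,WW}.

A knot $K$ therefore has an infinite sequence of triply graded homologies $\cH^k(K)$, one for each color $k$. They are defined one color at a time, and they have been computed only for special families; see \cite{HM,Xu}. String theory predicts that they form a single object, a Fock space built from elementary states called BPS states \cite{OV,GSV,GS}. The comparison of the colored Hopf link with the refined topological vertex in \cite{Yo} was an early test of the relation between link homology and string theory. We study the prediction for an arbitrary link.

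\begin{problem}\label{problem}
Is the homology of a link, summed over all colors, a free supercommutative algebra with finitely many BPS states in each color?
\end{problem}

\subsection{Colored homology and BPS states}

Let $L$ be an oriented link with set of components $I$. For a coloring $\bd\in\N^I$, let $\cH^{\bd}(L)$ be its unreduced triply graded homology over $\C$; see Section \ref{sec-hom}. We record the three gradings by variables $a,q,t$, and we write $P(V)$ for the Poincar\'e series of a triply graded space $V$. The {\bf parity} of an element of degree $a^{\alpha}q^{\lambda}t^{\tau}$ is $\alpha+\lambda+\tau$ modulo $2$.

A {\bf framing matrix} is a symmetric integer matrix $f=(f_{cc'})_{c,c'\in I}$, which we also regard as a bilinear form. Put
\[
\cH_f(L)=\bigoplus_{\bd\in\N^I}\cH^{\bd}_f(L),\qquad
\cH^{\bd}_f(L)=q^{-f(\bd,\bd)}\cH^{\bd}(L).
\]
Up to shifts linear in $\bd$, the diagonal entries of $f$ change the framings of the components. The other entries change the normalization of crossings between different components. Define $\Omega^f_{\bd}\in\Z[a^{\pm1},t^{\pm1}]((q))$ by
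\begin{equation}\label{eq-OV}
\sum_{\bd}\xi^{\bd}\,P(\cH_f^{\bd}(L))(-a,-q,-t)
=\Exp\Bigl(\sum_{\bd\neq0}\frac{\Omega^f_{\bd}(a,q,t)}{1-q^2}\,\xi^{\bd}\Bigr).
\end{equation}
Here $\xi=(\xi_c)_{c\in I}$ are formal variables, and $\Exp(\sum_M c_MM)=\prod_M(1-M)^{-c_M}$, where $M$ runs over monomials.

H. Ooguri and C. Vafa conjectured that, at the level of Euler characteristics, each $\Omega^f_{\bd}$ is a Laurent polynomial \cite{OV}. A finer form of this conjecture was stated in \cite{LMV} and proved in \cite{LP}. The refined conjecture keeps the variable $t$. It asks that $\Omega^f_{\bd}$ be a Laurent polynomial and that its coefficients, with the appropriate signs, count states \cite{GKS}; see also \cite{KN}. It does not follow from the unrefined statement, because Poincar\'e series satisfy no skein relation.

The knots--quivers correspondence \cite{KRSS} offers an explanation in examples. There the generating series is identified with the Poincar\'e series of the cohomological Hall algebra of a symmetric quiver \cite{KS}, and this algebra is free by a theorem of A. Efimov \cite{Ef}. For the colored polynomials of rational links the correspondence is proved in \cite{SW}; see also \cite{Hig}, and \cite{EKL} for a generalized form. These results compare generating series. They do not give a product on link homology.

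\subsection{First result: the homology is a free algebra}

We answer Problem \ref{problem}. To a braid word $\beta$ with closure $L$ we attach an explicit framing matrix $f_\beta$; see (\ref{eq-fbeta}). If $L$ is a knot and $\beta$ has $\ell_+$ positive and $\ell_-$ negative crossings, then $f_\beta=\ell_++2\ell_-$. Inequalities between matrices are entrywise.

\begin{theorem}[Theorem \ref{main1} in Section \ref{sec-free}]\label{intro1}
Let $L$ be the closure of $\beta$ and let $f\geq f_\beta$. Then $\cH_f(L)$ has a supercommutative product which preserves the color and the three gradings. There are finite-dimensional triply graded spaces $\BPS^f_{\bd}(L)$ and an isomorphism of graded algebras
\[
\cH_f(L)\simeq\Sym\Bigl(\bigoplus_{\bd\neq0}\BPS^f_{\bd}(L)\otimes\C[z]\Bigr),\qquad \deg z=q^2 .
\]
The graded isomorphism type of $\BPS^f_{\bd}(L)$ depends only on $L$, $f$ and $\bd$.
\end{theorem}

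Here $\Sym$ denotes the free supercommutative algebra.

\begin{corollary}[Corollary \ref{main2} in Section \ref{sec-free}]\label{intro2}
For every link, every framing matrix $f$ and every $\bd\neq0$, the series $\Omega^f_{\bd}$ is a Laurent polynomial with integer coefficients. If $f\geq f_\beta$, the coefficients of $\Omega^f_{\bd}(-a,-q,-t)$ are non-negative.
\end{corollary}

The bound $f_\beta$ is the same for all colors. Some bound is necessary, since positivity fails for the unknot with $f=-1$ (Remark \ref{rem-unknot}).

The proof has two parts. First, we show that the complexes for the $[i,j]$-crossings, taken over all $i$ and $j$, form a cocommutative coalgebra at the chain level. Its coproduct is the addition of divisors on the affine line, multiplied by explicit resultants. Dualizing and closing the braid gives the product. Second, we prove that a supercommutative algebra is free if it is translation invariant and its product is an isomorphism near every pair of disjoint divisors.

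Both parts have antecedents. The splitting of colored homology when alphabets are localized at distinct points is due to D. Rose and P. Wedrich \cite{RW,Wed}; see also \cite{HRW2}. The use of factorization over disjoint divisors to prove integrality comes from the factorization systems of M. Kontsevich and Y. Soibelman \cite{KS}. Our freeness criterion extends Efimov's theorem from shuffle algebras to modules which may have torsion. For the trivial braid, the part of Theorem \ref{intro1} in $a$-degree zero is the freeness and finiteness statement of that theorem.

\subsection{Second result: $\mathfrak{sl}_n$ homology from BPS states}

The potential of the matrix factorizations is additive under the addition of divisors. Hence it acts on our algebra by a derivation, and we obtain the following description of the homology $H_n^{\bd}(L)$ of Yonezawa and Wu.

\begin{theorem}[Theorem \ref{main3} in Section \ref{sec-sln}]\label{intro3}
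Let $f\geq f_\beta$ and $n\geq1$. The free algebra of Theorem \ref{intro1} has an odd derivation $Q_n$ with $Q_n^2=0$ which preserves the color. Its cohomology in color $\bd$ is $H_n^{\bd}(L)$, after the regrading $a=q^{2n+2}t^{-1}$ and an overall shift.
\end{theorem}

Thus one space of generators serves for all ranks and all exterior colors. Models of this kind were proposed for the unknot and for stable torus knots in \cite{GGS}.

We note the limits of these results. We treat exterior colors only, and we do not refine the genus expansion of \cite{LMV}. We do not claim that $\cH_f(L)$ comes from a finite quiver. The product is constructed from a braid word, and we prove only that its isomorphism type is independent of that word.

\subsection{Plan of the paper}

Section \ref{sec2} fixes notation for symmetric functions. Section \ref{sec3} states the algebraic results which we need. Section \ref{sec4} recalls the complexes for colored crossings, and Section \ref{sec5} constructs their coproduct. In Section \ref{sec6} we prove the main theorems and compute BPS states of the Hopf link. Two proofs postponed from Section \ref{sec3} are given in Section \ref{sec7}.

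\section{Symmetric functions and divisors}\label{sec2}

\subsection{Alphabets, resultants and traces}

An alphabet $X$ is a finite set of variables of degree $q^2$, and $\Lambda(X)$ is its ring of symmetric polynomials over $\C$. The closed points of $\Spec\Lambda(X)$ are the effective divisors of degree $|X|$ on $\C$. We write $X+Y$ for the disjoint union of alphabets, and $p_m$ for the $m$-th power sum. We put
\[
\res XY=\prod_{x\in X,\,y\in Y}(x-y),\qquad
\sum_{m\geq0}h_m(X-Y)u^m=\frac{\prod_{y\in Y}(1-yu)}{\prod_{x\in X}(1-xu)}.
\]
The inclusion $\Lambda(X+Y)\subset\Lambda(X)\otimes\Lambda(Y)$ is finite and free, and it corresponds to the addition of divisors. Its trace is
\[
\tr_{X,Y}(\varphi)=\sum_{\substack{S+T=X+Y\\ |S|=|X|}}\frac{\varphi(S,T)}{\res ST}.
\]

\begin{proposition}\label{prop-sym}
\begin{itemize}
\item[(1)] The map $\tr_{X,Y}$ is a $\Lambda(X+Y)$-linear map to $\Lambda(X+Y)$ of degree $q^{-2|X||Y|}$. Traces are associative. Exchanging $X$ and $Y$ multiplies the trace by $(-1)^{|X||Y|}$.
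\item[(2)] If $|S|=|U|$ and $m\geq0$, then
\[
\sum_{z\in S}\frac{z^m\res zU}{\res z{S-z}}=h_{m+1}(S-U).
\]
\item[(3)] Let $D'$ and $D''$ be divisors with disjoint supports. The completion of $\Lambda(X+Y)$ at $D'+D''$ maps isomorphically to the completion of $\Lambda(X)\otimes\Lambda(Y)$ at $(D',D'')$. On this factor of the completed ring, $\res XY$ is a unit and the trace is multiplication by $\res XY^{-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) The product of the sum with the Vandermonde determinant is an alternating polynomial, so the sum is a polynomial. The other claims follow from the multiplicativity of $\res{\cdot}{\cdot}$ in each argument.

(2) The left-hand side is the sum of the finite residues of $z^m\res zU/\res zS$. Expand this function at infinity.

(3) The first claim is Hensel's lemma. The second holds because $\tr_{X,Y}(\varphi)$ is the ordinary trace of $\varphi/\res XY$.
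\end{proof}

\subsection{Colored divisors}

Fix a finite set $I$. For $\bd\in\N^I$ put $|\bd|=\sum_cd_c$ and $\Lambda_{\bd}=\bigotimes_c\Lambda(X_c)$, where $|X_c|=d_c$. We write $p_m=\sum_cp_m(X_c)\in\Lambda_{\bd}$. A closed point $D=(D_c)$ of $\Spec\Lambda_{\bd}$ is called a {\bf colored divisor}. Its support is the union of the supports of the $D_c$. Two colored divisors are {\bf disjoint} if their supports are disjoint. For $\bd\neq0$, the colored divisors whose support is one point form the {\bf small diagonal}. It is an affine line with coordinate $p_1$.

For a finitely generated $\Lambda_{\bd}$-module $A$, let $A_D$ be its completion at $D$. We write $A'_{D'}\hot A''_{D''}$ for the completion of $A'\otimes_{\C}A''$ at $(D',D'')$. These operations are exact. If $A'\otimes A''$ is regarded as a module over $\Lambda_{\bd'+\bd''}$, then
\begin{equation}\label{eq-split}
(A'\otimes A'')_D=\bigoplus_{D=D'+D''}A'_{D'}\hot A''_{D''}.
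\end{equation}

\section{Factorizable superalgebras}\label{sec3}

\subsection{A criterion for freeness}

\begin{definition}\label{def-fact}
Let $A=\bigoplus_{\bd\in\N^I}A_{\bd}$ be a triply graded supercommutative algebra with $A_0=\C$. We call $A$ {\bf factorizable} if the following conditions hold.
\begin{itemize}
\item[(F1)] Each $A_{\bd}$ is a finitely generated graded $\Lambda_{\bd}$-module, and the product $A_{\bd'}\otimes A_{\bd''}\to A_{\bd'+\bd''}$ is $\Lambda_{\bd'+\bd''}$-linear.
\item[(F2)] For disjoint $D'$ and $D''$, the product $A_{D'}\hot A_{D''}\to A_{D'+D''}$ is an isomorphism.
\item[(F3)] For each $u\in\C$ there is an algebra automorphism of $A$ which preserves every $A_{\bd}$ and is semilinear for the translation $x\mapsto x+u$ of all variables. It need not preserve the $q$-grading.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm-crit}
Let $A$ be factorizable. Put $\fa=\bigoplus_{\bd\neq0}A_{\bd}$ and $V=\fa/\fa^2$. Then each $V_{\bd}$ is a graded free $\C[p_1]$-module of finite rank, and $A\simeq\Sym V$ as graded algebras.
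\end{theorem}

\begin{proof}
See Section \ref{sec-critproof}.
\end{proof}

\subsection{Signs}

Our products will first commute according to a sign rule which involves several gradings. The following standard device converts this into supercommutativity; compare \cite[Section 2.6]{KS}.

\begin{lemma}\label{lem-sign}
Let $E$ be an algebra graded by a lattice $\Gamma$, and let $b$ be a symmetric integral bilinear form on $\Gamma$. Suppose that $xy=(-1)^{b(\gamma,\gamma')}yx$ for $x,y$ of degrees $\gamma,\gamma'$. After a change of the product by signs, $E$ is supercommutative for the parity $\bar\gamma=b(\gamma,\gamma)\bmod2$.

An operator $u$ of degree $\kappa$ with $u(xy)=u(x)y+(-1)^{b(\kappa,\gamma)}xu(y)$ becomes a superderivation after a change by signs. Two such operators which commute up to $(-1)^{b(\kappa,\kappa')}$ then supercommute.
\end{lemma}

\begin{proof}
The form $b(\gamma,\gamma')+\bar\gamma\bar\gamma'$ is alternating modulo $2$. So it equals $\psi(\gamma,\gamma')+\psi(\gamma',\gamma)$ for some bilinear form $\psi$. Replace $xy$ by $(-1)^{\psi(\gamma,\gamma')}xy$ and $u(x)$ by $(-1)^{\psi(\kappa,\gamma)}u(x)$.
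\end{proof}

\subsection{Perturbation of a free algebra}

The next statement is a variant of the filtered models of \cite{HS}.

\begin{proposition}\label{prop-model}
Let $E=\bigoplus_{\bd}E_{\bd}$ be a triply graded supercommutative algebra in which each $E_{\bd}$ has bounded $a$-degree. Let $d_0$ and $d_1$ be anticommuting derivations of square zero which preserve the color and have degrees $t$ and $a^{-1}q^{2n+2}$. Suppose that $H(E,d_0)\simeq\Sym V$ with $V_0=0$.

Then $\Sym V$ has a color-preserving derivation $Q$ of square zero, whose components have degrees $t\,(a^{-1}q^{2n+2}t^{-1})^p$ with $p\geq1$, such that
\[
H(\Sym V,Q)\simeq H(E,d_0+d_1).
\]
This is an isomorphism of algebras. It respects the color and the bigrading obtained by setting $a=q^{2n+2}t^{-1}$.
\end{proposition}

\begin{proof}
See Section \ref{sec-modelproof}.
\end{proof}

\section{Colored planar diagrams and link homology}\label{sec4}

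\subsection{Bimodules for the resolutions of an $[i,j]$-crossing}

Consider an upward $[i,j]$-crossing. Attach alphabets $X_1,X_2$ to its lower left and lower right ends, and $Y_1,Y_2$ to its upper left and upper right ends. Thus $|X_1|=|Y_2|=i$ and $|X_2|=|Y_1|=j$.

For $0\leq k\leq\min(i,j)$, the $k$-th resolution is a ladder with two rungs. The lower rung carries an alphabet $M$ of size $j-k$ from right to left. The upper rung carries an alphabet $N$ of size $i-k$ from left to right. Between the rungs, the right edge carries an alphabet $B$ of size $k$. The bimodule $W_k=W_k^{i,j}$ is the tensor product of the seven rings of symmetric polynomials, modulo the relations which identify symmetric polynomials according to
\[
X_2=M+B,\qquad Y_2=N+B,\qquad X_1+M=Y_1+N.
\]
We put $W_k=0$ for other $k$. The ring $W_k$ is finite and free over $\Lambda(X_1)\otimes\Lambda(X_2)$ and over $\Lambda(Y_1)\otimes\Lambda(Y_2)$. It is generated by these two rings and $\Lambda(B)$.

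Call a closed point of $\Spec W_k$ {\bf generic} if $X_1+X_2$ consists of distinct points. The map to $\Spec(\Lambda(X_1)\otimes\Lambda(X_2))$ is \'etale at generic points. By freeness, an element of $W_k$ is determined by its values at these points. Fix generic boundary values and put
\[
S=X_2\cap Y_2,\qquad U=X_1\cap Y_1.
\]
Then $|S|=|U|$ and $Y_2-X_1=S-U$. The points of $\Spec W_k$ with these boundary values are the $k$-element subsets $B\subset S$. We write $\varphi(B)$ for the value of $\varphi$ at such a point.

\begin{proposition}[cf. \cite{RW,HRW1}]\label{prop-chi}
For $m\geq0$ there are bimodule maps $\chi^+_m\colon W_{k-1}\to W_k$ and $\chi^-_m\colon W_{k+1}\to W_k$ given at generic points by
\begin{align*}
(\chi_m^+\varphi)(B)&=\sum_{z\in B}\frac{z^m}{\res z{B-z}}\,\varphi(B-z),\\
(\chi_m^-\varphi)(B)&=\sum_{z\in S-B}\frac{z^m\res z{X_1}}{\res z{N-z}}\,\varphi(B+z).
\end{align*}
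They satisfy $(\chi^\pm_0)^2=0$ and
\begin{equation}\label{eq-htpy}
\chi^+_m\chi^-_{m'}+\chi^-_{m'}\chi^+_m=h_{m+m'+1}(Y_2-X_1).
\end{equation}
\end{proposition}

\begin{proof}
Represent $\varphi$ by a symmetric polynomial in $B$ with coefficients in the boundary rings. The first formula is a trace $\tr_{z,B-z}$. In the second formula we may let $z$ run over all of $N$, because the other points of $N$ lie in $X_1$. It is then a trace $\tr_{z,N-z}$. So both formulas define elements of $W_k$. Their generic values do not depend on the representative.

In $(\chi_0^\pm)^2$, the two orders in which a pair of points is moved contribute with opposite signs. For (\ref{eq-htpy}), note that
\[
\frac{\res z{X_1}}{\res z{N-z}}=\frac{\res zU}{\res z{S-B-z}}\qquad(z\in S-B).
\]
Let $z\in B$ and $z'\in S-B$. The coefficients of $\varphi(B-z+z')$ in the two composites agree except for a factor $(z'-z)^{-1}$ in one and $(z-z')^{-1}$ in the other. They cancel. The total coefficient of $\varphi(B)$ is $\sum_{z\in S}z^{m+m'}\res zU/\res z{S-z}$. Now apply Proposition \ref{prop-sym} (2).
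\end{proof}

\begin{definition}
The complexes for the positive and the negative $[i,j]$-crossing are $C^\pm_{i,j}=q^{-ij}K^\pm_{i,j}$, where
\[
K^+_{i,j}=\Bigl(\bigoplus_kt^kq^{k(k-1)}W_k,\ \chi_0^+\Bigr),\qquad
K^-_{i,j}=\Bigl(\bigoplus_kt^{-k}q^{k(k+1)}W_k,\ \chi_0^-\Bigr).
\]
\end{definition}

These are the usual Rickard complexes written in coordinates. Indeed, a bimodule map of the required degree between adjacent terms is unique up to a scalar \cite{Wu,HRW1}. For $\min(i,j)=1$ they are the two-term complexes of \cite{Yo} with zero potential, up to shift.

\subsection{Homology of a closed braid}\label{sec-hom}

Let $\beta$ be a braid word with closure $L$. For a component $c\in I$, let $r_c$ be its number of strands and $w_c$ the sum of the signs of its self-crossings. The numbers $e_c^\pm=(r_c-1\pm w_c)/2$ are integers.

Given $\bd$, attach an alphabet of size $d_c$ to each strand of $c$. Let $R_{\bd}$ be the tensor product of the rings of symmetric polynomials of all strands. The tensor product of the complexes $C^\pm$ along $\beta$ is a complex $C_{\bd}(\beta)$ of $R_{\bd}$-bimodules. We apply Hochschild cohomology $\HH(R_{\bd},-)$ to each term and record the Hochschild degree by $a$.

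We use the following known result, in the normalization of \cite{HRW2}.

\begin{theorem}[\cite{WW}; see also \cite{MSV,Cau,HRW2}]\label{thm-known}
The complexes $C^\pm$ satisfy the braid relations up to homotopy equivalence, and $C^-_{j,i}$ is inverse to $C^+_{i,j}$. The homology $H(\HH(R_{\bd},C_{\bd}(\beta)))$ is invariant under conjugation. A positive stabilization of a strand of color $k$ shifts it by $q^{-k}t^k$, and a negative one shifts it by $a^kq^{-2k^2-k}$.
\end{theorem}

Hence the following triply graded space is an invariant of the colored link:
\begin{equation}\label{eq-H}
\cH^{\bd}(L)=\prod_{c\in I}q^{(r_c-w_c)d_c^2}\,(qt^{-1})^{e^+_cd_c}\,(qa^{-1})^{e_c^-d_c}\cdot H\bigl(\HH(R_{\bd},C_{\bd}(\beta))\bigr).
\end{equation}
For the unknot with color $k$, its Poincar\'e series is $q^{k^2}u_k$, where
\[
u_k=\prod_{l=1}^k\frac{1+aq^{-2l}}{1-q^{2l}}.
\]

\section{A coproduct on complexes for colored crossings}\label{sec5}

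\subsection{Definition for an $[i,j]$-crossing}

Let $i=i'+i''$, $j=j'+j''$ and $k=k'+k''$. Replacing each of the seven alphabets $Z$ by $Z'+Z''$ defines a ring homomorphism
\[
\Delta\colon W_k^{i,j}\longrightarrow W_{k'}^{i',j'}\otimes W_{k''}^{i'',j''}.
\]
It does not commute with the differentials. We correct it by resultants.

\begin{definition}
The map $\delta^\pm\colon K^\pm_{i,j}\to K^\pm_{i',j'}\otimes K^\pm_{i'',j''}$ has components $\rho^\pm\cdot\Delta$, where
\[
\rho^+=\res{B'}{B''},\qquad
\rho^-=\res{N'}{N''}\res{B'}{X_1''}\res{X_1'}{B''}.
\]
\end{definition}

We use the Koszul sign rule for the $t$-grading in tensor products of complexes and in the exchange of two factors.

\begin{proposition}\label{prop-delta}
\begin{itemize}
\item[(1)] The maps $\delta^\pm$ are chain maps, linear over the boundary rings of $K^\pm_{i,j}$. The map $\delta^+$ has degree $q^0$ and $\delta^-$ has degree $q^{2i'i''}$.
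\item[(2)] They are coassociative and counital. Exchanging the two factors preserves $\delta^+$ and multiplies $\delta^-$ by $(-1)^{i'i''}$.
\item[(3)] Choose boundary divisors with $X_1'=Y_2'$, $X_2'=Y_1'$, $X_1''=Y_2''$ and $X_2''=Y_1''$, such that the primed divisors are disjoint from the double primed ones. Complete the target of $\delta^\pm$ at this point and the source at the sum. Then $\delta^\pm$ becomes an isomorphism.
\end{itemize}
\end{proposition}

\begin{proof}
(1) We check the chain map identity at points where all the lower divisors together consist of distinct points. There $S=S'+S''$. In $(\delta^\pm\chi_0^\pm\varphi)(B',B'')$, separate the terms with primed $z$ from those with double primed $z$.

For the positive crossing we have
\[
\frac{\rho^+}{\res z{B-z}}=
\begin{cases}
\dfrac{\res{B'-z}{B''}}{\res z{B'-z}}&(z\in B'),\\[2ex]
(-1)^{k'}\dfrac{\res{B'}{B''-z}}{\res z{B''-z}}&(z\in B'').
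\end{cases}
\]
The numerators are the values of $\rho^+$ at the points where $\varphi$ is evaluated.

For the negative crossing, $\varphi$ is evaluated at the point obtained by moving $z$ from $N$ to $B$. Let $\rho^-_z$ be the value of $\rho^-$ there. Since $|X_1'|-|N'|=k'$, we have
\[
\rho^-\frac{\res z{X_1''}}{\res z{N''}}=\rho^-_z\quad(z\in S'-B'),\qquad
\rho^-\frac{\res z{X_1'}}{\res z{N'}}=(-1)^{k'}\rho^-_z\quad(z\in S''-B'').
\]
The remaining factors of $\res z{X_1}/\res z{N-z}$ are the coefficients of $\chi_0^-$ in the primed and the double primed complex, respectively. In both cases we obtain
\[
\delta^\pm\chi_0^\pm=(\chi_0^\pm\otimes1+(-1)^{k'}1\otimes\chi_0^\pm)\,\delta^\pm.
\]
The $q$-degrees of $\rho^+$ and $\rho^-$ are $2k'k''$ and $2(i'i''+k'k'')$. The shift of the source exceeds that of the target by $2k'k''$. This gives the degrees.

(2) The map $\Delta$ is coassociative and cocommutative. Each $\rho^\pm$ is multiplicative in the primed data and in the double primed data, and equals $1$ if one of them is empty. The exchange multiplies $\rho^+$ by $(-1)^{k'k''}$ and $\rho^-$ by $(-1)^{i'i''+k'k''}$. The Koszul sign is $(-1)^{k'k''}$.

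(3) The completion of $W_k^{i,j}$ is the product of its complete local rings at the points with the given boundary. At such a point, each of $M,N,B$ splits uniquely into a part lying in the primed support and a part lying in the double primed support. This gives a bijection with the points, having the given boundary, of the rings $W^{i',j'}_{k'}\otimes W^{i'',j''}_{k''}$ for $k'+k''=k$.

Apply Proposition \ref{prop-sym} (3) to each of the seven alphabets and to the three alphabets which occur in the defining relations. It shows that $\Delta$ is an isomorphism on corresponding complete local rings. Finally, $\rho^\pm$ is a unit there.
\end{proof}

\subsection{The coproduct for a braid}

From now on, $K_{\bd}$ denotes the tensor product of the complexes $K^\pm$ along the {\it inverse} word $\beta^{-1}$. Let $\nu_c$ be the number of negative crossings of $\beta^{-1}$ whose lower left end lies on the component $c$, and put $\nu=\operatorname{diag}(\nu_c)$.

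Let $\bd=\bd'+\bd''$. Addition of alphabets gives an inclusion $R_{\bd}\subset R_{\bd'}\otimes R_{\bd''}$. The tensor product of the maps $\delta^\pm$ is a chain map of $R_{\bd}$-bimodules
\[
\delta\colon K_{\bd}\longrightarrow K_{\bd'}\otimes K_{\bd''}.
\]
By Proposition \ref{prop-delta}, it has degree $q^{2\nu(\bd',\bd'')}$. It is coassociative and counital, and it is cocommutative up to $(-1)^{\nu(\bd',\bd'')}$.

A colored divisor $D$ determines a point of $\Spec R_{\bd}$, by placing $D_c$ on every strand of $c$. We denote this point by $D$ as well.

\begin{proposition}\label{prop-local}
\begin{itemize}
\item[(1)] Complete the bimodule complex $K_{\bd}$ at a pair of closed points of $\Spec R_{\bd}$. The result is contractible unless the upper point is obtained from the lower one by carrying each divisor along its strand.
\item[(2)] Let $D=D'+D''$ with $D'$ and $D''$ disjoint. Complete $K_{\bd}$ at $D$ on both sides, and complete $K_{\bd'}\otimes K_{\bd''}$ at $(D',D'')$ on both sides. Then $\delta$ becomes a homotopy equivalence of complexes of bimodules.
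\end{itemize}
\end{proposition}

\begin{proof}
The symmetric polynomials on all edges of the braid diagram act on $K_{\bd}$, and $K_{\bd}$ is finite over $R_{\bd}$. Hence its completion is a finite direct sum of complexes, indexed by assignments of divisors to the edges. Each summand is a completed tensor product of completed crossing complexes.

Suppose that an assignment has $X_1\neq Y_2$ at some crossing. Then some $h_m(Y_2-X_1)$ with $m\geq1$ acts invertibly on the summand. It is null-homotopic by (\ref{eq-htpy}), so the summand is contractible. If $X_1=Y_2$ and the summand is nonzero, then $X_2=Y_1$ as well. So only the assignment which is constant along each strand can contribute. This proves (1).

The same argument applies to $K_{\bd'}\otimes K_{\bd''}$. Therefore both complexes in (2) are homotopy equivalent, by inclusion and projection, to their summands for the constant assignments. The component of $\delta$ between these summands is an isomorphism by Proposition \ref{prop-delta} (3).
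\end{proof}

\section{The algebra of a link}\label{sec6}

\subsection{Definition of the product}\label{sec-prod}

Choose one base strand on each component. This gives an inclusion $\Lambda_{\bd}\subset R_{\bd}$. Fix a symmetric matrix $m=(m_{cc'})$ of non-negative integers. Define
\[
T\colon R_{\bd'}\otimes R_{\bd''}\to R_{\bd},\qquad
T(\varphi)=\tr\Bigl(\varphi\prod_{c,c'}\res{X'_c}{X''_{c'}}^{m_{cc'}}\Bigr).
\]
Here $X'_c$ and $X''_c$ are the alphabets on the base strands, and $\tr$ is the tensor product of the traces of all strands.

Let $K_{\bd}^\vee=\Hom_{R_{\bd}}(K_{\bd},R_{\bd})$ be the complex of functionals which are linear over the lower alphabets. It is a complex of $R_{\bd}$-bimodules. We have a chain map of $R_{\bd}$-bimodules
\[
\mu\colon K_{\bd'}^\vee\otimes K_{\bd''}^\vee\to K_{\bd}^\vee,\qquad
\mu(\varphi'\otimes\varphi'')=T\circ(\varphi'\otimes\varphi'')\circ\delta.
\]

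\begin{definition}
Put $E_{\bd}=\HH(R_{\bd},K_{\bd}^\vee)$, with the differential $d_0$ induced from $K_{\bd}^\vee$. The product on $E=\bigoplus_{\bd}E_{\bd}$ is the composite
\begin{align*}
E_{\bd'}\otimes E_{\bd''}
&\xrightarrow{\ \sim\ }\HH(R_{\bd'}\otimes R_{\bd''},K^\vee_{\bd'}\otimes K^\vee_{\bd''})\\
&\longrightarrow\HH(R_{\bd},K^\vee_{\bd'}\otimes K^\vee_{\bd''})
\xrightarrow{\ \mu\ }E_{\bd}.
\end{align*}
The first map is the K\"unneth isomorphism, and the second is restriction of Hochschild cochains.
\end{definition}

Put $\varepsilon=m+\operatorname{diag}(\nu_c-r_c)$ and $G=H(E,d_0)$.

\begin{proposition}\label{prop-prod}
The product is associative and unital, and it is a chain map for $d_0$. It has degree $q^{2\varepsilon(\bd',\bd'')}$. If $x\in E_{\bd'}$ and $y\in E_{\bd''}$ have $(a,t)$-degrees $(\alpha',\tau')$ and $(\alpha'',\tau'')$, then
\[
xy=(-1)^{\alpha'\alpha''+\tau'\tau''+\varepsilon(\bd',\bd'')}yx .
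\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop-sym} (1), the maps $T$ are associative. They have degree $q^{2(\varepsilon-\nu)(\bd',\bd'')}$ and are commutative up to $(-1)^{(\varepsilon-\nu)(\bd',\bd'')}$. Together with the properties of $\delta$, this shows that $\mu$ is associative and unital and has the stated degree. It also shows that $\mu$ is commutative up to $(-1)^{\tau'\tau''+\varepsilon(\bd',\bd'')}$. The K\"unneth isomorphism is associative, commutative up to $(-1)^{\alpha'\alpha''}$, and natural for restriction and for bimodule maps.
\end{proof}

\begin{proposition}\label{prop-fact}
The algebra $G$ satisfies (F1), (F2) and (F3).
\end{proposition}

\begin{proof}
We use that Hochschild cohomology of finitely generated bimodules commutes with completion, as does homology.

(F1) The module $G_{\bd}$ is finitely generated over $R_{\bd}$. By Proposition \ref{prop-local} (1), it is supported where all strands of each component carry the same divisor. This subvariety maps isomorphically to $\Spec\Lambda_{\bd}$. Hence $G_{\bd}$ is finitely generated over $\Lambda_{\bd}$, and its completions at $D$ over $\Lambda_{\bd}$ and over $R_{\bd}$ agree. The product is $R_{\bd}$-linear by construction.

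(F2) Let $D=D'+D''$ with $D'$ and $D''$ disjoint. By Proposition \ref{prop-sym} (3), we may identify the completion of $R_{\bd}$ at $D$ with that of $R_{\bd'}\otimes R_{\bd''}$ at $(D',D'')$. On this factor, restriction of Hochschild cohomology is the identity and $T$ is multiplication by a unit. So the completed product is obtained by applying $\HH$ to a unit multiple of the transpose of the map in Proposition \ref{prop-local} (2). That map is a homotopy equivalence.

(F3) Translation of all variables acts on all the rings above. The formulas for $\chi_0^\pm$, $\rho^\pm$ and $T$ involve only differences of variables. So translation commutes with the differentials, with $\delta$ and with $T$. It therefore acts on $G$ by algebra automorphisms.
\end{proof}

\subsection{Freeness and integrality}\label{sec-free}

Let $s$ be the symmetric matrix for which $s(\bd,\bd)$ is the sum of $ij$ over all $[i,j]$-crossings of $\beta$. Thus $s_{cc}$ is the number of self-crossings of $c$, and $s_{cc'}$ is half the number of crossings between $c$ and $c'$. The latter is an integer. Put
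\begin{equation}\label{eq-fbeta}
f_\beta=s+\operatorname{diag}(\nu_c-w_c).
\end{equation}

\begin{theorem}\label{main1}
For $f\geq f_\beta$, the space $\cH_f(L)$ is a factorizable supercommutative algebra. It is isomorphic to $\Sym(\bigoplus_{\bd\neq0}\BPS^f_{\bd}(L)\otimes\C[z])$, where $\BPS^f_{\bd}(L)$ is finite-dimensional and
\[
P(\BPS_{\bd}^f(L))(a,q,t)=\Omega_{\bd}^f(-a,-q,-t).
\]
\end{theorem}

\begin{corollary}\label{main2}
For every framing matrix $f$ we have $\Omega^f_{\bd}\in\Z[a^{\pm1},q^{\pm1},t^{\pm1}]$. For $f\geq f_\beta$, the polynomial $\Omega^f_{\bd}(-a,-q,-t)$ has non-negative coefficients.
\end{corollary}

\begin{proof}[{\bf Proof of Theorem \ref{main1}}]
Take $m=f-f_\beta$ in Section \ref{sec-prod}. We have $C_{\bd}(\beta^{-1})=q^{-s(\bd,\bd)}K_{\bd}$. The inverse of an invertible complex is its dual, so $C_{\bd}(\beta)\simeq q^{s(\bd,\bd)}K_{\bd}^\vee$ by Theorem \ref{thm-known}. Since $f=\varepsilon+s+\operatorname{diag}(r_c-w_c)$, formula (\ref{eq-H}) gives
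\begin{equation}\label{eq-shift}
\cH_f^{\bd}(L)\simeq\prod_c(qt^{-1})^{e_c^+d_c}(qa^{-1})^{e_c^-d_c}\cdot q^{-\varepsilon(\bd,\bd)}G_{\bd}.
\end{equation}

By Proposition \ref{prop-prod}, the product has degree zero on $\bigoplus_{\bd}q^{-\varepsilon(\bd,\bd)}E_{\bd}$. Lemma \ref{lem-sign} makes it supercommutative for the parity $\alpha+\tau+\varepsilon(\bd,\bd)$. All $q$-degrees in $E_{\bd}$ are even, so after the shift this parity is the total degree modulo $2$. The remaining shift in (\ref{eq-shift}) is linear in $\bd$ and has even total degree. It affects neither homogeneity nor parity.

By Proposition \ref{prop-fact}, the algebra $\cH_f(L)$ is factorizable. Apply Theorem \ref{thm-crit}, and put $z=p_1$ and $\BPS^f_{\bd}(L)=V_{\bd}/p_1V_{\bd}$. After the substitution $(a,q,t)\mapsto(-a,-q,-t)$, the Poincar\'e series of $\Sym V$ is $\Exp$ of that of $V$. Comparison with (\ref{eq-OV}) gives the formula for $P(\BPS^f_{\bd}(L))$. In particular, this polynomial does not depend on $\beta$.
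\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{main2}}]
Both claims hold for $f\geq f_\beta$ by Theorem \ref{main1}. We extend the first claim to all $f$. This could also be deduced from \cite[Section 6.1]{KS}.

Fix $\bd$. By finite generation, each $P(\cH^{\mathbf e}(L))$ is a Laurent polynomial in $a,t$ whose coefficients are rational functions of $q$. Their poles in $\C$ lie at $0$ and at roots of unity. Invert (\ref{eq-OV}) by the logarithm and M\"obius inversion. This expresses $\Omega^f_{\bd}$ as a finite sum of terms
\[
(-1)^{\lambda'(f)}q^{\lambda(f)}g(a,q,t),
\]
where $\lambda,\lambda'$ are integral linear forms in the entries of $f$, and $g$ is a function of the same kind which does not depend on $f$.

Let $\zeta$ be a root of unity of order $o$, and let $f$ vary in one residue class modulo $2o$. Substitute $q=\zeta(1+u)$. Every coefficient of the principal part in $u$ is then a polynomial function of $f$. It vanishes for all $f\geq f_\beta$ in the class, hence on the whole class. So $\Omega^f_{\bd}$ has no pole in $\C^\times$. Its expansion at $q=0$ has integer coefficients by (\ref{eq-OV}).
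\end{proof}

\begin{remark}\label{rem-unknot}
For the trivial braid we have $f_\beta=0$. In $a$-degree zero the product is $T$, which is, up to signs, the shuffle product of \cite{KS} for the quiver with $f_{cc'}$ arrows from $c$ to $c'$.

For the unknot with $f=-1$, the $a$-degree zero parts in colors $1$ and $2$ have the series $q^2/(1-q^2)$ and $q^8/((1-q^2)(1-q^4))$. So the $a$-degree zero part of $\Omega_2^{-1}$ is $-q^4$. Positivity therefore cannot hold for all framings.
\end{remark}

\subsection{The potential as a derivation}\label{sec-sln}

Let $F_{\bd}\in R_{\bd}$ be the sum of $p_{n+1}$ over all strands. This is the potential of \cite{Yo,Wu}. Its left and right actions agree on every bimodule considered above. For such a bimodule, the operator
\[
(\iota\varphi)(g_1,\dots,g_{\alpha-1})=\sum_{l=0}^{\alpha-1}(-1)^l\varphi(g_1,\dots,g_l,F_{\bd},g_{l+1},\dots,g_{\alpha-1})
\]
on normalized Hochschild cochains has square zero and anticommutes with the Hochschild differential. It induces an operator $d_1$ of degree $a^{-1}q^{2n+2}$ on $\HH$.

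The operator $\iota$ comes from a null-homotopy of $F_{\bd}\otimes1-1\otimes F_{\bd}$ on the bar resolution of $R_{\bd}$. The Koszul matrix factorization of the identity braid gives such a null-homotopy on the Koszul resolution. Any two of them induce the same operator on $\HH$, because negative self-extensions of $R_{\bd}$ vanish. So, up to sign, $d_1$ is the differential in the following known result.

\begin{theorem}[\cite{Ras} for color $1$, \cite{Wed} in general]\label{thm-RW}
For the bimodule of a resolution of a colored braid, the cohomology of $(\HH,d_1)$ is concentrated in Hochschild degree zero. Up to shift, it is the homology of the matrix factorization of the closed diagram. Under these identifications, the complex $H(\HH(R_{\bd},C_{\bd}(\beta)),d_1)$ computes $H_n^{\bd}(L)$ up to an overall shift.
\end{theorem}

Here $H_n^{\bd}(L)=0$ if some color exceeds $n$.

\begin{theorem}\label{main3}
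For $f\geq f_\beta$, the free algebra $\cH_f(L)$ has a color-preserving odd derivation $Q_n$ of square zero. After setting $a=q^{2n+2}t^{-1}$, it has degree $t$, and its cohomology in color $\bd$ is $H^{\bd}_n(L)$ up to an overall shift.
\end{theorem}

\begin{proof}
The element $F_{\bd'+\bd''}$ maps to $F_{\bd'}\otimes1+1\otimes F_{\bd''}$. For cochains $\varphi,\psi$ of degrees $\alpha,\alpha'$, the K\"unneth map is represented by
\begin{multline*}
(\varphi\times\psi)(g_1\otimes g'_1,\dots,g_{\alpha+\alpha'}\otimes g'_{\alpha+\alpha'})\\
=\varphi(g_1,\dots,g_\alpha)\,g_{\alpha+1}\cdots g_{\alpha+\alpha'}\otimes
g'_1\cdots g'_\alpha\,\psi(g'_{\alpha+1},\dots,g'_{\alpha+\alpha'}).
\end{multline*}
A normalized cochain vanishes when one of its arguments is $1$. Hence
\[
\iota(\varphi\times\psi)=\iota\varphi\times\psi+(-1)^\alpha\varphi\times\iota\psi.
\]
Moreover, $\iota$ commutes with restriction and with bimodule maps. By Lemma \ref{lem-sign}, $d_0$ and $d_1$ become anticommuting derivations of the supercommutative algebra $E$, shifted as in (\ref{eq-shift}).

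Each $E_{\bd}$ is a bounded double complex, and $K_{\bd}^\vee$ is homotopy equivalent to a shift of $C_{\bd}(\beta)$. So Theorem \ref{thm-RW} shows that $H(E_{\bd},d_0+d_1)$ is a shift of $H_n^{\bd}(L)$. The algebra $H(E,d_0)$ is free by Theorem \ref{main1}. Now apply Proposition \ref{prop-model}.
\end{proof}

\subsection{Example: BPS states of the $[k,1]$-colored Hopf link}

Let $\beta=\sigma_1^2$ and $f=f_\beta$. Then $f(\bd,\bd)=(d_1+d_2)^2$, and $\cH_f^{(k,0)}$ has Poincar\'e series $u_k$.

For $\bd=(k,1)$ with $k\geq1$, put $R=\Lambda(X)\otimes\C[x]$ and $W=R\otimes_{\Lambda(X+x)}R$. The complex of the full twist is homotopy equivalent to
\[
W\xrightarrow{\ x\otimes1-1\otimes x\ }q^{-2}t\,W\longrightarrow q^{-2}t^2R,
\]
where the second map is multiplication \cite{HRW1}. The module $\HH(R,W)$ is free over $R$, with series $q^{2k}u_k(1+aq^{-2k-2})/(1-q^2)$. The first map induces zero on $\HH$. The second induces an isomorphism after $\res xX$ is inverted, so it induces an injection. Therefore
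\[
P(\cH_f^{(k,1)})=\frac{u_k}{1-q^2}\Bigl(1-q^{-2}t^2+q^{-2k-2}(a+t^2)\Bigr).
\]
This formula also holds for $k=0$. It is a triply graded form of the computation in \cite{Yo}.

Put $Z(\xi)=\sum_ku_k\xi^k$ and $S(\xi)=Z(q^{-2}\xi)/Z(\xi)=\sum_kS_k\xi^k$. The identity $(1-q^{2k})u_k=(1+aq^{-2k})u_{k-1}$ gives
\[
S(\xi)=1+q^{-2}\xi\,S(\xi)+aq^{-4}\xi\,S(\xi)S(q^{-2}\xi).
\]
The part of the free algebra with $d_2=1$ is the tensor product of the part with $d_2=0$ and the generators with $d_2=1$. Dividing by $Z(\xi)$, we obtain
\[
P(\BPS^f_{(k,1)})=q^{-2}(a+t^2)\,S_k(a,q)\qquad(k\geq1).
\]
The recursion shows directly that this is a Laurent polynomial with non-negative coefficients. The values $S_k(1,1)$ are the large Schr\"oder numbers. So these spaces have dimensions $4,12,44,180,\dots$.

\section{Proofs of Theorem \ref{thm-crit} and Proposition \ref{prop-model}}\label{sec7}

\subsection{Proof of Theorem \ref{thm-crit}}\label{sec-critproof}

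By (F1), each $(\fa^j)_{\bd}$ is a $\Lambda_{\bd}$-submodule of $A_{\bd}$. It vanishes for $j>|\bd|$. Put $\gr A=\bigoplus_j\fa^j/\fa^{j+1}$. The product induces a surjective algebra homomorphism
\[
\pi\colon\Sym V\longrightarrow\gr A.
\]
The ring $\Lambda_{\bd}$ acts on $(\Sym V)_{\bd}$ through the addition of divisors. This module is finitely generated, and $\pi$ is $\Lambda_{\bd}$-linear.

\medskip\noindent
{\it Step 1: the module $V_{\bd}$.}
If the support of $D$ has at least two points, then $D$ is the sum of two disjoint nonzero colored divisors. By (F2) we get $V_D=0$. So $V_{\bd}$ is supported on the small diagonal, and it is therefore finitely generated over $\C[p_1]$. The support of its $\C[p_1]$-torsion submodule is a finite subset of the line. By (F3) this subset is invariant under all translations, so it is empty. Hence $V_{\bd}$ is a graded free $\C[p_1]$-module.

\medskip\noindent
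{\it Step 2: $\gr A$ and $\Sym V$ satisfy (F2).}
Let $D=D'+D''$ with $D'$ and $D''$ disjoint. By (\ref{eq-split}), the module $(\fa^j)_D$ is the sum of the images of $A_{D_1}\hot\cdots\hot A_{D_j}$, over all decompositions $D=D_1+\dots+D_j$ with $D_l\neq0$.

Each $D_l$ splits uniquely as $D_l'+D_l''$ according to the two supports, and $A_{D_l}=A_{D_l'}\hot A_{D_l''}$ by (F2). Let $j'$ and $j''$ be the numbers of nonzero $D_l'$ and of nonzero $D_l''$. Then $j'+j''\geq j$. By commutativity, the image in question lies in the image of $(\fa^{j'})_{D'}\hot(\fa^{j''})_{D''}$. Conversely, $\fa^{j'}\fa^{j''}\subset\fa^{j'+j''}$. So the isomorphism (F2) identifies the $\fa$-adic filtration of $A_D$ with the tensor product filtration. Exactness of $\hot$ gives (F2) for $\gr A$.

Next consider a nonzero summand $V_{D_1}\hot\cdots\hot V_{D_j}$ of $(V^{\otimes j})_D$. By Step 1, each $D_l$ is supported at one point, so it is a part of $D'$ or a part of $D''$. Hence
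\[
(V^{\otimes j})_D=\bigoplus_{j'+j''=j}\operatorname{Ind}_{\mathfrak S_{j'}\times\mathfrak S_{j''}}^{\mathfrak S_j}\Bigl((V^{\otimes j'})_{D'}\hot(V^{\otimes j''})_{D''}\Bigr).
\]
Taking coinvariants gives (F2) for $\Sym V$.

\medskip\noindent
{\it Step 3: products have no submodule on the small diagonal.}
The function $g=|\bd|\,p_2-p_1^2\in\Lambda_{\bd}$ vanishes on the small diagonal. We claim that it acts injectively on $(\Sym^jV)_{\bd}$ for $j\geq2$.

In characteristic zero, this module is a direct summand of the sum of the modules $V_{\bd_1}\otimes\cdots\otimes V_{\bd_j}$ with $\sum_l\bd_l=\bd$. Let $z_l$ be the operator $p_1/|\bd_l|$ on the $l$-th factor. By Step 1, the tensor product is free over $\C[z_1,\dots,z_j]$, and $p_2-|\bd_l|z_l^2$ is nilpotent on the $l$-th factor. So $g$ acts as
\[
\sum_{l<l'}|\bd_l|\,|\bd_{l'}|\,(z_l-z_{l'})^2
\]
plus a commuting nilpotent operator. The displayed polynomial is nonzero, so it acts injectively. The claim follows.

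\medskip\noindent
{\it Step 4: $\pi$ is injective.}
We use induction on $|\bd|$. Suppose that $D$ is not on the small diagonal. Write $D=D'+D''$ with disjoint nonzero summands. By Step 2 we have $\pi_D=\pi_{D'}\hot\pi_{D''}$, which is an isomorphism by induction. So the kernel of $\pi$ in color $\bd$ is supported on the small diagonal, and $g$ acts nilpotently on it.

The kernel is the direct sum of its intersections with the $\Sym^jV$. For $j\geq2$ these vanish by Step 3. For $j\leq1$ the map $\pi$ is the identity. Hence $\pi$ is an isomorphism.

Finally, choose a graded linear section $V\to\fa$. It induces an algebra map $\Sym V\to A$ whose associated graded map is $\pi$. The filtrations are finite in each color, so this map is an isomorphism. \qed

\subsection{Proof of Proposition \ref{prop-model}}\label{sec-modelproof}

Filter all spaces increasingly by the $a$-degree. The filtration is finite in each color, and the associated graded differential of $d=d_0+d_1$ is $d_0$. All maps below are homogeneous for the bigrading obtained by setting $a=q^{2n+2}t^{-1}$. Choose a triply graded linear map $\theta_0\colon V\to\ker d_0$ which represents the generators of $H(E,d_0)$.

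We construct $Q$, strictly lowering the filtration, together with a filtered map of differential algebras
\[
\theta\colon(\Sym V,Q)\longrightarrow(E,d)
\]
whose leading term on $V$ is $\theta_0$. We use induction on $|\bd|$. Suppose that both are defined on the subalgebra $A'$ generated by the $V_{\mathbf e}$ with $|\mathbf e|<|\bd|$.

Consider the cone $E_{\bd}\oplus A'_{\bd}[1]$, with differential $(x,y)\mapsto(dx+\theta y,-Qy)$. The map $A'_{\bd}\to H(E_{\bd},d_0)$ is injective with cokernel $V_{\bd}$. So $v\mapsto(\theta_0v,0)$ is a homotopy equivalence from $V_{\bd}$, with zero differential, to the associated graded complex of the cone.

The homological perturbation lemma gives a differential $Q'$ on $V_{\bd}$ which strictly lowers the filtration. It also gives a filtered chain map from $(V_{\bd},Q')$ to the cone with leading term $(\theta_0,0)$. Write this map as $v\mapsto(\theta v,-Q''v)$. The chain map identities are
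\[
d\theta v=\theta(Q'v+Q''v),\qquad QQ''v+Q''Q'v=0.
\]
Define $Qv=Q'v+Q''v$. Then $d\theta v=\theta Qv$ and $Q^2v=0$. Extend $Q$ as a derivation and $\theta$ as an algebra map. The two identities hold on generators, hence everywhere. This completes the induction.

The associated graded map of $\theta$ is a quasi-isomorphism, because $H(E,d_0)$ is free on $V$. Therefore $\theta$ is a quasi-isomorphism. \qed

\begin{thebibliography}{HRW2}

\bibitem[Cau]{Cau} S. Cautis, \emph{Remarks on coloured triply graded link invariants}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Ef]{Ef} A. I. Efimov, \emph{Cohomological Hall algebra of a symmetric quiver}, Compos. Math. 148 (2012).

\bibitem[EKL]{EKL} T. Ekholm, P. Kucharski and P. Longhi, \emph{Knot homologies and generalized quiver partition functions}, Lett. Math. Phys. 113 (2023).

\bibitem[GKS]{GKS} S. Garoufalidis, P. Kucharski and P. Su{\l}kowski, \emph{Knots, BPS states, and algebraic curves}, Comm. Math. Phys. 346 (2016).

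\bibitem[GGS]{GGS} E. Gorsky, S. Gukov and M. Sto\v{s}i\'c, \emph{Quadruply-graded colored homology of knots}, Fund. Math. 243 (2018).

\bibitem[GSV]{GSV} S. Gukov, A. Schwarz and C. Vafa, \emph{Khovanov--Rozansky homology and topological strings}, Lett. Math. Phys. 74 (2005).

\bibitem[GS]{GS} S. Gukov and M. Sto\v{s}i\'c, \emph{Homological algebra of knots and BPS states}, Geom. Topol. Monogr. 18 (2012).

\bibitem[HS]{HS} S. Halperin and J. Stasheff, \emph{Obstructions to homotopy equivalences}, Adv. Math. 32 (1979).

\bibitem[Hig]{Hig} J. A. Higgins, \emph{A geometric approach to the links-quivers correspondence II: rational links}, arXiv:2603.01312.

\bibitem[HM]{HM} M. Hogancamp and A. Mellit, \emph{Torus link homology}, arXiv:1909.00418.

\bibitem[HRW1]{HRW1} M. Hogancamp, D. E. V. Rose and P. Wedrich, \emph{A skein relation for singular Soergel bimodules}, arXiv:2107.08117.

\bibitem[HRW2]{HRW2} M. Hogancamp, D. E. V. Rose and P. Wedrich, \emph{Link splitting deformation of colored Khovanov--Rozansky homology}, arXiv:2107.09590.

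\bibitem[KN]{KN} M. Kameyama and S. Nawata, \emph{Refined large $N$ duality for knots}, arXiv:1703.05408.

\bibitem[Kh]{Kh} M. Khovanov, \emph{Triply-graded link homology and Hochschild homology of Soergel bimodules}, Internat. J. Math. 18 (2007).

\bibitem[KR1]{KR1} M. Khovanov and L. Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008).

\bibitem[KR2]{KR2} M. Khovanov and L. Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol. 12 (2008).

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

\bibitem[KRSS]{KRSS} P. Kucharski, M. Reineke, M. Sto\v{s}i\'c and P. Su{\l}kowski, \emph{Knots-quivers correspondence}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem[LMV]{LMV} J. M. F. Labastida, M. Mari\~no and C. Vafa, \emph{Knots, links and branes at large $N$}, J. High Energy Phys. 2000, no. 11, 007.

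\bibitem[LP]{LP} K. Liu and P. Peng, \emph{Proof of the Labastida--Mari\~no--Ooguri--Vafa conjecture}, J. Differential Geom. 85 (2010).

\bibitem[MSV]{MSV} M. Mackaay, M. Sto\v{s}i\'c and P. Vaz, \emph{The $1,2$-coloured HOMFLY-PT link homology}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[OV]{OV} H. Ooguri and C. Vafa, \emph{Knot invariants and topological strings}, Nuclear Phys. B 577 (2000).

\bibitem[Ras]{Ras} J. Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. 19 (2015).

\bibitem[RW]{RW} D. E. V. Rose and P. Wedrich, \emph{Deformations of colored $\mathfrak{sl}_N$ link homologies via foams}, Geom. Topol. 20 (2016).

\bibitem[SW]{SW} M. Sto\v{s}i\'c and P. Wedrich, \emph{Rational links and DT invariants of quivers}, Int. Math. Res. Not. IMRN (2021).

\bibitem[WW]{WW} B. Webster and G. Williamson, \emph{A geometric construction of colored HOMFLYPT homology}, Geom. Topol. 21 (2017).

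\bibitem[Wed]{Wed} P. Wedrich, \emph{Exponential growth of colored HOMFLY-PT homology}, Adv. Math. 353 (2019).

\bibitem[Wu]{Wu} H. Wu, \emph{A colored $\mathfrak{sl}(N)$ homology for links in $S^3$}, Dissertationes Math. 499 (2014).

\bibitem[Xu]{Xu} Y. Xu, \emph{Colored HOMFLY homology for positive two-strand torus knots}, arXiv:2611.35424.

\bibitem[Yo]{Yo} Y. Yonezawa, \emph{Quantum $(\mathfrak{sl}_n,\wedge V_n)$ link invariant and matrix factorizations}, Nagoya Math. J. 204 (2011); arXiv:0906.0220.

\end{thebibliography}

\end{document}
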